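\documentclass[12pt]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\begin{document}
\title{Unique disjointness is hard to certify in the multiparty number-on-the-forehead model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a corruption lemma for disjointness in the number-on-the-forehead model with any fixed number $k$ of players. It implies that unique disjointness requires nondeterministic communication $n^{\Omega_k(1)}$, and $\Omega(n^{1/3})$ when $k=3$. To our knowledge the previous bound was $\Omega(\log n)$ for every $k\ge3$. The main tool is a regularity lemma for cylinder intersections in any number of dimensions, with quasipolynomial bounds. We do not improve the known $\Omega(\sqrt n)$ bound on the randomized complexity of disjointness.
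\end{abstract}

\section{Introduction}
In the number-on-the-forehead model \cite{CFL}, $k$ players evaluate a function of $x_1,\ldots,x_k$, and player $v$ sees every argument but $x_v$. The inputs that produce a given transcript form a cylinder intersection, the multiparty counterpart of a rectangle. In the disjointness problem the arguments are subsets of $[n]$, and the players must decide whether
$$W=|x_1\cap\cdots\cap x_k|$$
is zero. In \emph{unique} disjointness they are promised that $W\le1$.

For two players, the hardness of disjointness is explained by Razborov's corruption lemma \cite{Raz}: a rectangle containing many pairs with $W=0$ contains a comparable share of the pairs with $W=1$. The lemma applies to randomized and nondeterministic protocols alike. Its nondeterministic form is the source of the exponential lower bounds on extended formulations in \cite{FMPTW}.

For three or more players no such lemma was known. Lee and Shraibman \cite{LS} and Chattopadhyay and Ada \cite{CA} obtained polynomial randomized lower bounds without one, by treating a protocol as a short \emph{signed} combination of cylinder intersections. That approach cannot give a corruption lemma. The function $(W-1)^2$ is nonnegative, equals one when $W=0$, vanishes when $W=1$, and is a signed sum of only $(n+1)^2$ cylinder intersections. A proof must therefore use the structure of an individual cylinder intersection.

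We prove the lemma for every fixed $k$. Let $\mu_0$ and $\mu_1$ be the laws of $k$ independent random sets of density $\Theta(n^{-1/k})$, conditioned on $W=0$ and $W=1$ respectively. We show that every cylinder intersection $R$ satisfies
$$\mu_1(R)\ge\tfrac14\,\mu_0(R)-\exp(-n^{\alpha_k}),$$
where $\alpha_k>0$ is a very small constant. For $k=3$, with a smaller constant in place of $1/4$, we obtain the error term $\exp(-\Omega(n^{1/3}))$. This is optimal for these distributions.

These results fall short of the main open problem in the area, which is whether disjointness requires linear randomized communication for $k\ge3$. What they provide is a polynomial lower bound for disjointness in models where the signed methods stop at $\log n$.

\subsection{Related work}
The best randomized lower bound for disjointness is Sherstov's $\Omega(\sqrt n/(k2^k))$ \cite{She}. It also holds for quantum protocols, for which it is essentially tight when $k$ is fixed. Rao and Yehudayoff \cite{RY} proved a deterministic bound of $\Omega(n/4^k)$.

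Polynomial nondeterministic bounds are known for disjointness without the promise \cite{She}, but they use the fact that inputs with large $W$ must be rejected. Under the promise, the best bound we can extract from earlier work is $\Omega(\log n)$: a cover by $M$ cylinder intersections gives a protocol of cost $kM$, to which the randomized bounds apply.

Babai, Frankl, and Simon \cite{BFS} analyzed two independent random sets. Beame, Pitassi, Segerlind, and Wigderson \cite{BPSW} applied two-party corruption to three-party protocols in which one player speaks only once, at the start.

Our methods descend from Kelley and Meka \cite{KM}. Kelley, Lovett, and Meka \cite{KLM} brought spreadness to three-party communication, and Kelley and Lyu \cite{KL} sharpened their bounds. Decomposition and counting theorems for spread graphs appear in \cite{AFKLM,FHHK}, and spreadness relative to a sparse host is used in \cite{JLLOS}.

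The closest work is that of Wang, Wu, and Yang \cite{WWY}. They use graph decompositions to prove a three-party corruption bound for a problem about unitary matrices, and so separate quantum from randomized communication. For $k\ge4$ the graphs in these arguments become hypergraphs.

\subsection{Overview of techniques}
As in hypergraph regularity \cite{Gow,NRS}, we describe a piece of a cylinder intersection by one function $f_S$ for each nonempty proper $S\subset[k]$. Following \cite{KM,KLM}, we ask only that $f_S$ has no denser part that can be defined by functions of fewer variables. This can be arranged by density increments.

The difficulty is that increments for large sets $S$ make the functions on small sets extremely sparse, far sparser than the scale at which the large ones are spread. We therefore use a graded notion of spreadness, in which a test may be much sparser in its low-dimensional factors than in its high-dimensional ones. The cost of the increments then adds up rather than compounds.

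Spreadness gives upper bounds on counts. For lower bounds we use a two-dimensional form of the Kelley--Meka positivity argument. The polynomial $12+8a+8b-3ab$ has a negative mixed term, yet Cauchy--Schwarz bounds it in terms of $20+5aa'$, which has none. Upper bounds on a few large configurations thus give a lower bound on the configuration we want.

Finally, for most $i$, a regular piece stays regular when we condition on $i\in x_1\cap\cdots\cap x_k$. So it contains about the expected number of inputs that intersect at $i$.

\subsection{Consequences for nondeterminism}
The corruption lemma gives polynomial lower bounds for certifying unique disjointness, and for protocols whose acceptance probability is exponentially small. It also extends to every fixed $k$ the exponential gap between quantum and classical nondeterminism that de Wolf \cite{Wol} found for the total function $[W\ne1]$. See Section~\ref{sec:nondet}.

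\section{Preliminaries and notation}
Fix $k\ge3$. Implied constants depend only on $k$, logarithms are natural, and $n$ is sufficiently large. Put
$$\rho=n^{-1/k}/64,\qquad \lambda=\rho^kn=64^{-k}.$$
Let $\pi$ be the law of a random subset of $[n]$ that contains each element independently with probability $\rho$. Unless stated otherwise, all variables are independent with law $\pi$. Let $w_i$ be the indicator of $i\in x_1\cap\cdots\cap x_k$, so that $W=\sum_iw_i$. Let $\mu_t$ be $\pi^k$ conditioned on $W=t$.

A \emph{cylinder intersection} is a set whose indicator is a product of $k$ Boolean functions, the $v$th of which does not depend on $x_v$. We write $x_S=(x_v)_{v\in S}$.

For a nonzero function $g\ge0$ of one set, let $\core(g)$ be the intersection of all sets in its support, and let
$$\|g\|_*=(2\rho)^{|\core(g)|}\max g .$$
If $\Ex g=1$ then $\|g\|_*\ge2^{|\core(g)|}$, because the support has probability at most $\rho^{|\core(g)|}$. We call $g$ \emph{clean} if $\Ex g=1$ and $\Ex[g\,\one_{I\subseteq x}]\le(2\rho)^{|I|}$ for every $I$ disjoint from $\core(g)$.

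We use the chain rule for relative entropy and two other standard properties.

\begin{fact}\label{fact:kl}
For distributions $P,Q$ and any event $E$, we have $(\sqrt{P(E)}-\sqrt{Q(E)})^2\le\KL(P\|Q)$. If $Q$ is a product distribution, then $\sum_i\KL(P_i\|Q_i)\le\KL(P\|Q)$.
\end{fact}

\section{The Method}
List the subsets of $[k]$ of sizes $2,\ldots,k-1$ as $S_1,\ldots,S_N$, in order of nondecreasing size. Thus $N=2^k-k-2$. The \emph{index} of $S_l$ is $l$, and every singleton has index $0$. Passing to a strict superset strictly increases the index.

A \emph{system of length $j$} assigns to each set $S$ of index at most $j$ a nonnegative function $f_S(x_S)$. We write $f_{<l}$ and $f_{\le l}$ for the products of the $f_T$ of index less than $l$ and at most $l$. A superscript $S$ restricts the product to $T\subseteq S$. In particular $f^S=\prod_{\emptyset\ne T\subseteq S}f_T$. Empty products equal one.

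A \emph{cell inside $S$} is a system $b$ with values in $[0,1]$ such that $b_T=1$ unless $T\subsetneq S$. We also write $b$ for the product of all its factors.

Throughout, $\eps>0$ is small in terms of $k$, and $d$ is an even integer that is large in terms of $k$ and $\eps$. Define
$$D_{N+1}=d,\qquad s_l=D_{l+1}^5,\qquad D_l=D_{l+1}^{10}\qquad(0\le l\le N).$$
Smaller indices have much larger scales, and
\begin{equation}\label{eq:scales}
\prod_{m=l+1}^N D_m^2\le D_{l+1}^{5/2}.
\end{equation}

\begin{definition}
A system $f$ of length $j$ is \emph{$(\eps,r)$-spread} if each singleton factor has mean one and the following holds for every $S=S_a$ with $a\le j$. We have $f_S\le e^{D_a}$, and every cell $b$ inside $S$ satisfies
\begin{equation}\label{eq:spread}
\Ex[f^Sb]\le(1+\eps)\,\Ex[f^S_{<a}\,b]+\sum_l e^{-rs_l}\,\Ex[f^S_{<l}\,b_{<l}],
\end{equation}
where $l$ ranges over the indices of the nonempty proper subsets of $S$. The system is \emph{$(\eps,r)$-regular} if also $\Ex f^S\ge1-\eps$ for all these $S$. It is \emph{clean} if its singleton factors are clean.
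\end{definition}

By scaling, (\ref{eq:spread}) extends to factors $0\le b_T\le e^{u_T}$. The $l$th error term is then multiplied by $\exp(\sum u_T)$, where the sum is over the $T$ of index at least $l$.

The method consists of the next two theorems, proved in Sections~\ref{sec:count} and~\ref{sec:reg}.

\begin{theorem}[Counting]\label{th:count}
There is a constant $C=C(k)\ge N$ with the following property. If $f$ is $(\eps,1)$-regular of length $j$, and $\mathcal L$ is a downward closed family of nonempty sets of index at most $j$, then
$$\Big|\,\Ex\prod_{S\in\mathcal L}f_S-1\Big|\le C\eps .$$
\end{theorem}

\begin{theorem}[Regularity]\label{th:reg}
Let $R$ be a cylinder intersection and let $\sigma\le1$ be a real function with $\Ex[\sigma\one_R]\ge e^{-d}$. Then there is a clean $(\eps,2)$-regular system $f$ of length $N$ with
$$\prod_v\|f_{\{v\}}\|_*\le e^{D_0}\qquad\text{and}\qquad\Ex[\sigma f_{\le N}]>0.$$
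\end{theorem}

\begin{remark}
By duality, every cylinder intersection is within $L_1$ distance $e^{-d}$ of a nonnegative combination of such products $f_{\le N}$. All the scales are polynomial in $d$.
\end{remark}

\section{Techniques for counting}\label{sec:count}
\subsection{Upper bounds}
A \emph{pattern} $\mathcal H$ is a downward closed family of nonempty sets, called faces, on a finite vertex set. Each vertex has a type in $[k]$. The vertices of a face have distinct types, which form a set of index at most $j$. The face inherits this type and index.

Give each vertex its own variable. For a face $e$, let $f_e$ be the factor of the corresponding type, evaluated at the variables of $e$. Put $t(\mathcal H)=\Ex\prod_{e\in\mathcal H}f_e$. A pattern is \emph{admissible} if each face of index $l$ is strictly contained in at most $D_{l+1}^3$ faces.

\begin{lemma}\label{lem:upper}
If $f$ is $(\eps,1)$-spread and $\mathcal H$ is admissible, then $t(\mathcal H)\le(1+2\eps)^{|\mathcal H|}$.
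\end{lemma}

\begin{proof}
We use induction on $|\mathcal H|$. If all faces are singletons then $t(\mathcal H)=1$. Otherwise take a maximal face $e$ with $|e|\ge2$, and fix the variables outside $e$.

For nonempty $e'\subsetneq e$, let $b_{e'}$ be the product of the $f_{e''}$ with $e''\not\subseteq e$ and $e''\cap e=e'$. If $e'$ has index $m$, there are at most $D_{m+1}^3$ such factors, each at most $e^{D_{m+1}}$. Apply the scaled form of (\ref{eq:spread}), multiply by the factors on faces disjoint from $e$, and average. This gives
$$t(\mathcal H)\le(1+\eps)\,t(\mathcal H\setminus\{e\})+\sum_l\exp(-s_l+2^kD_{l+1}^4)\,t(\mathcal H_l).$$
Here $\mathcal H_l$ consists of the faces whose intersection with $e$ is empty or has index less than $l$. Each $\mathcal H_l$ is an admissible pattern smaller than $\mathcal H$. The coefficients in the sum add up to at most $\eps$.
\end{proof}

\subsection{Lower bounds}
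Define vectors in $\mathbb R^2$ by $\phi_\pm(a)=\frac15\big(4+a,\ \pm2(a-1)\big)$. Then
\begin{equation}\label{eq:psi}
\psi(a,b):=\langle\phi_+(a),\phi_-(b)\rangle=\frac{12+8a+8b-3ab}{25},\qquad
\langle\phi_\pm(a),\phi_\pm(a')\rangle=\frac{4+aa'}5 .
\end{equation}

\begin{lemma}\label{lem:psi}
Let $f$ be $(\eps,1)$-spread and let $\mathcal L$ be as in Theorem~\ref{th:count}. Let $S\ne S'$ be maximal members of $\mathcal L$, each of size at least two. Then
$$\Ex\Big[\psi(f_S,f_{S'})\prod_{T\in\mathcal L\setminus\{S,S'\}}f_T\Big]\le1+O(\eps).$$
\end{lemma}

\begin{proof}
Choose $y\in S\setminus S'$ and $z\in S'\setminus S$. We remove every factor that involves both $y$ and $z$ by H\"older's inequality, and then apply Cauchy--Schwarz.

Let $T_1,\ldots,T_q$ be the members of $\mathcal L$ that contain both $y$ and $z$, in decreasing order of index. We construct patterns $\mathcal H_a$, each with $M_a$ \emph{marked pairs} $(e,e')$ of vertex sets of types $(S,S')$. Start from $\mathcal H_0=\mathcal L\setminus\{S,S'\}$, with the single marked pair $(S,S')$.

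At step $a$, let $l$ be the index of $T_a$ and put $p=D_l^2$, an even integer. Let $U$ be the set of vertices whose type lies in $T_a$. Glue $p$ copies of $\mathcal H_{a-1}$, with their marked pairs, along $U$, and delete the faces of type $T_a$. The result is $\mathcal H_a$, and $M_a=pM_{a-1}$. The construction has four properties.
\begin{enumerate}
\item $\mathcal H_a$ is downward closed, since the types strictly containing $T_a$ were deleted earlier. It contains all nonempty proper subsets of the marked sets.
\item The marked sets are distinct. Indeed, neither $S$ nor $S'$ is contained in $T_a$, so every marked set has a vertex outside $U$.
\item There are at most $M_a$ faces of each type.
\item A face of index $m$ is strictly contained in at most $2^kD_{m+1}^{5/2}$ faces and marked sets. For a surviving face, this number grows at step $a$ only if its type is strictly contained in $T_a$. In that case $l>m$ and it grows by a factor of at most $D_l^2$, so (\ref{eq:scales}) applies.
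\end{enumerate}

Put $I_a=\Ex\big[\prod_{e\in\mathcal H_a}f_e\prod_{(e,e')\text{ marked}}\psi(f_e,f_{e'})\big]$. Let $\mathcal U$ consist of the faces of $\mathcal H_{a-1}$ inside $U$. Then $I_{a-1}=\Ex[G\prod_{e\in\mathcal U}f_e]$, where $G$ is the average of all other factors over the variables outside $U$. By H\"older's inequality and the bound $f_{T_a}\le e^{D_l}$,
$$|I_{a-1}|^p\le t(\mathcal U)^{p-1}\,\Ex\Big[G^p\prod_{e\in\mathcal U}f_e\Big]\le t(\mathcal U)^{p-1}e^{D_lM_{a-1}}I_a .$$
Lemma~\ref{lem:upper} gives $t(\mathcal U)\le(1+2\eps)^{2^kM_{a-1}}$. Therefore
\begin{equation}\label{eq:step}
|I_{a-1}|^{1/M_{a-1}}\le(1+O(\eps))\,I_a^{1/M_a}.
\end{equation}

The vertices $y$ and $z$ are never copied, and no face of $\mathcal H_q$ contains both. Let $\omega$ denote the variables of all other vertices. Split the product over $\mathcal H_q$ as $A(\omega)B(x_y,\omega)B'(x_z,\omega)$, according to whether a face contains neither vertex, $y$, or $z$. The product of the $\psi$'s equals $\langle\Phi(x_y,\omega),\Phi'(x_z,\omega)\rangle$, where $\Phi=\bigotimes\phi_+(f_e)$ and $\Phi'=\bigotimes\phi_-(f_{e'})$. By Cauchy--Schwarz,
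$$I_q^2\le\Ex_\omega\big[A\,\|\Ex_{x_y}B\Phi\|^2\big]\cdot\Ex_\omega\big[A\,\|\Ex_{x_z}B'\Phi'\|^2\big].$$
By (\ref{eq:psi}), the first factor equals
$$\Ex\Big[A(\omega)B(x_y,\omega)B(x_y',\omega)\prod_{(e,e')\text{ marked}}\frac{4+f_e(x_y,\omega)f_e(x_y',\omega)}5\Big].$$
Expanding the product gives a convex combination of pattern counts. By the four properties, each of these patterns is admissible and has at most $2^{k+1}M_q$ faces. The same holds for the second factor. Lemma~\ref{lem:upper} now gives $|I_q|^{1/M_q}\le1+O(\eps)$, and (\ref{eq:step}) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:count}]
The upper bound is Lemma~\ref{lem:upper}. For the lower bound we use induction on $|\mathcal L|$. If $\mathcal L$ has at most one maximal member of size at least two, then $t(\mathcal L)\ge1-\eps$ by the definition of regularity. Otherwise take two such members $S,S'$. By Lemma~\ref{lem:psi} and induction,
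$$3t(\mathcal L)\ge12\,t(\mathcal L\setminus\{S,S'\})+8\,t(\mathcal L\setminus\{S\})+8\,t(\mathcal L\setminus\{S'\})-25-O(\eps)\ge3-O(\eps).$$
The induction has depth less than $2^k$, so the constant depends only on $k$.
\end{proof}

\section{Regular systems from cylinder intersections}\label{sec:reg}
We build a regular system one factor at a time. The first step is to show that the factors outside a set $S$ can be discarded when we bound the weight of a cell inside $S$.

\subsection{Projecting to a face}
\begin{lemma}\label{lem:proj}
Let $f$ be $(\eps,r)$-spread of length $j-1$, where $r\ge1$. Let $b$ be a cell inside $S=S_j$. Put
$$P_l=\Ex[f_{<l}b_{<l}],\qquad L_l=\Ex[f^S_{<l}b_{<l}],\qquad\beta_l=e^{-(r-1/2)s_l},\qquad\Sigma=\sum_{l<j}\beta_lP_l .$$
Then for every $l\le j$ and every function $u(x_S)$ with values in $[0,1]$,
\begin{equation}\label{eq:proj}
\Ex[f_{<l}b_{<l}u]\le(1+\eps)^N\,\Ex[f^S_{<l}b_{<l}u]+\Sigma .
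\end{equation}
Moreover $\Sigma\le4\sum_{l<j}\beta_lL_l$.
\end{lemma}

\begin{proof}
Remove the factors $f_{S_a}$ with $a<l$ and $S_a\not\subseteq S$, in decreasing order of $a$. When the turn of $f_{S_a}$ comes, no other remaining factor is attached to a superset of $S_a$. Fix the variables outside $S_a$. Group the factors that are not part of $f^{S_a}$ according to their intersection with $S_a$, and apply the scaled form of (\ref{eq:spread}). The main term removes $f_{S_a}$ at the price of a factor $1+\eps$.

Consider the error term of index $m$, so that $m=0$ or $S_m\subsetneq S_a$. It retains all of $f_{<m}b_{<m}$. The factors of index $m$ disappear, except for singletons outside $S_a$ when $m=0$, and these average to at most one. Each factor of $f$ of larger index contributes at most $e^{D_{m+1}}$, whether it is scaled away or retained. All remaining factors are at most one. This error term is therefore at most $\exp(-rs_m+ND_{m+1})P_m$.

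There are at most $N$ removals, so the errors total at most $\Sigma$. After the removals, the singleton factors outside $S$ average to one. This proves (\ref{eq:proj}).

Taking $u=1$ gives $P_l\le2L_l+\Sigma$. Multiply by $\beta_l$, sum over $l<j$, and use $\sum_l\beta_l\le1/2$ to get the last claim.
\end{proof}

\subsection{Density increments}
Put
$$\eps_j=(100C)^{j-N}\eps,\qquad r_j=N+2-j,\qquad \Delta_{l,j}=D_{l+1}^6\prod_{m=l+1}^jD_m^2\quad(0\le l\le j\le N).$$
By (\ref{eq:scales}), $\Delta_{l,j}<D_l$. A system $g$ has \emph{size at most} $(d_0,\ldots,d_j)$ if $\prod_v\|g_{\{v\}}\|_*\le e^{d_0}$ and $g_{S_l}\le e^{d_l}$ for $1\le l\le j$. The point of the next lemma is that the growth in size does not depend on the initial size.

\begin{lemma}\label{lem:inc}
Let $g$ be a system of length $j$ with $\Ex g_{\le0}\le1$ and size at most $(d_l)$, where $0\le d_l\le D_l-\Delta_{l,j}$. Suppose that $\sigma\le1$ and
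\begin{equation}\label{eq:hyp}
\Ex[\sigma g_{\le j}]>\sum_{l\le j}e^{-r_js_l}\,\Ex g_{<l}.
\end{equation}
Then there is a clean $(\eps_j,r_j)$-regular system $f$ of length $j$, of size at most $(d_l+\Delta_{l,j})$, with $\Ex[\sigma f_{\le j}]>0$.
\end{lemma}

\begin{proof}
We use induction on $j$.

\emph{Base case.} This is the familiar decomposition into spread pieces (compare \cite{GPW,ALWZ}). Let $t=r_0s_0$ and $\delta=e^{-t}/k$. Fix $v$, and start with the remainder $g'=g_{\{v\}}$. While $\Ex g'>\delta\,\Ex g_{\{v\}}$, choose $I\supseteq\core(g_{\{v\}})$ maximizing $\Ex[g'\one_{I\subseteq x}]/(2\rho)^{|I|}$, and remove the piece $g'\one_{I\subseteq x}$ from $g'$.

By maximality the piece, normalized to mean one, is clean and has core $I$. Before normalization its mean is at least $(2\rho)^{|I|-|\core(g_{\{v\}})|}\Ex g'$. So after normalization its $\|\cdot\|_*$ is at most $\|g_{\{v\}}\|_*/(\delta\,\Ex g_{\{v\}})$.

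Expand $g_{\le0}$ as a sum of products of pieces and final remainders. The terms that involve a remainder have total mean at most $k\delta=e^{-t}$. By (\ref{eq:hyp}), some product of pieces has positive inner product with $\sigma$. Also $\Ex g_{\le0}>e^{-t}$. The size of the normalized product is thus at most $d_0+k\log k+(k+1)t\le d_0+D_1^6$.

\emph{The value of a system.} Now let $j\ge1$, $S=S_j$, and $\gamma=\eps_j/4$. Let $f$ be any clean $(\eps_{j-1},r_{j-1})$-regular system of length $j-1$. Theorem~\ref{th:count} gives $\Ex f_{<j}\ge1-\gamma/25$. We also have $(1+\eps_{j-1})^N\le1+\gamma$.

Let $O$ be the product of the factors $f_T$ with $T\not\subseteq S$. Define
$$\omega=\Ex[\sigma O\mid x_S],\qquad\bar\omega=\min(\max(\omega,0),2),\qquad\val(f)=\Ex[f^S_{<j}\bar\omega]\le4 .$$
We claim that every function $q(x_S)$ with values in $[0,1]$ satisfies
\begin{equation}\label{eq:val}
\Ex[\sigma qf_{<j}]\le\val(f)+e^{-s_{j-1}}.
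\end{equation}
Let $\omega_1=\Ex[O\mid x_S]\ge\omega$, and let $u$ be the indicator of $\omega_1>2$. Then $q\omega\le\bar\omega+\omega_1u$, so it suffices to bound $\tau=\Ex[f_{<j}u]$. Lemma~\ref{lem:proj} with $b=1$, for which $L_l\le2$, gives $\tau\le(1+\gamma)\tau/2+8\sum_{l<j}\beta_l$. Since $r_{j-1}\ge3$, we get $\tau\le e^{-s_{j-1}}$.

\emph{Starting.} Apply the induction hypothesis to the factors of $g$ of index less than $j$, with the function $e^{-d_j}(\sigma g_S-e^{-r_js_j})\le1$. Its hypothesis follows from (\ref{eq:hyp}), because $d_j\le s_l$ for $l<j$ and $r_{j-1}=r_j+1$. By (\ref{eq:val}) with $q=e^{-d_j}g_S$, the resulting system $f$ satisfies
\begin{equation}\label{eq:start}
\val(f)\ge\tfrac14e^{-d_j-r_js_j}\ge2e^{-d_j-\Delta_{j,j}}\ge e^{-D_j}.
\end{equation}

\emph{Incrementing.} Given the current $f$, put $V=\val(f)$. Let $q=\bar\omega/\omega$ where $\omega>0$, and $q=0$ elsewhere. Suppose that some cell $b$ inside $S$ violates
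\begin{equation}\label{eq:stop}
\Ex[\sigma qf_{<j}b]\le(1+\gamma)VP_j+\sum_{l<j}e^{-r_{j-1}s_l}P_l ,
\end{equation}
in the notation of Lemma~\ref{lem:proj}. Apply the induction hypothesis to the system $(f_Tb_T)$ and the function $\sigma q-(1+\gamma)V$. Multiplying by $b$ does not increase the size, since maxima can only fall and cores can only grow. We obtain a system $f'$ with
$$\Ex[\sigma qf'_{<j}]>(1+\gamma)(1-\gamma/25)V .$$
By (\ref{eq:val}) and (\ref{eq:start}), $\val(f')\ge(1+\gamma/2)V$. Replace $f$ by $f'$ and repeat.

The value stays between $e^{-D_j}$ and $4$, so we use the induction hypothesis fewer than $D_j^2$ times in all. Each use adds at most $\Delta_{l,j-1}$ to the $l$th size. As $D_j^2\Delta_{l,j-1}=\Delta_{l,j}$, the size hypothesis holds at every use, and the final sizes are as claimed.

\emph{Stopping.} When (\ref{eq:stop}) holds for every cell, define $f_S=\bar\omega/V$. Then $\Ex f^S=1$, and $f_S\le e^{d_j+\Delta_{j,j}}$ by (\ref{eq:start}). Also
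$$\Ex[\sigma f_{\le j}]=\Ex[f^S_{<j}\,\omega\bar\omega]/V>0 .$$

It remains to verify (\ref{eq:spread}). We have $\Ex[f^Sb]=\Ex[\sigma qf_{<j}b]/V$, and $1/V\le e^{s_l/2}$ for $l<j$. So (\ref{eq:stop}) and Lemma~\ref{lem:proj} give
$$\Ex[f^Sb]\le(1+\gamma)P_j+\Sigma\le(1+\gamma)^2L_j+12\sum_{l<j}\beta_lL_l,\qquad\beta_l=e^{-(r_j+1/2)s_l}.$$
If $l\ge1$ and $S_l\not\subseteq S$, then $L_l=L_{l+1}$. Move each such term up to the next index that belongs to a subset of $S$. Since $\beta_l$ increases with $l$, each remaining $L_l$ with $l<j$ has coefficient at most $12N\beta_l\le e^{-r_js_l}$. The coefficient of $L_j$ is at most $(1+\gamma)^2+\gamma\le1+\eps_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:reg}]
For $|S|=k-1$, let $g_S$ be the corresponding Boolean factor of $\one_R$. Let all other factors be one. Apply Lemma~\ref{lem:inc} with $j=N$ and all $d_l=0$. Hypothesis (\ref{eq:hyp}) holds because $\sum_le^{-2s_l}<e^{-d}$.
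\end{proof}

\section{Applications}
\subsection{A corruption lemma for any number of players}
\begin{theorem}\label{th:main}
Fix $k\ge3$ and let $\alpha_k=10^{-2^k}$. For all large $n$, every cylinder intersection $R$ satisfies
$$\mu_1(R)\ge\tfrac14\,\mu_0(R)-\exp(-n^{\alpha_k}).$$
\end{theorem}

\begin{proof}
Let $\eps$ be a small constant, and let $d$ be an even integer between $2n^{\alpha_k}$ and $4n^{\alpha_k}$. Then $D_0=O(n^{10^{-k-1}})$, so $D_0\log n=o(n^{1/k})$. Put
$$\sigma=\tfrac\lambda3\one_{W=0}-\one_{W=1}.$$
Since $\Pr[W=1]=\lambda\Pr[W=0]/(1-\rho^k)=\Omega(1)$, it suffices to prove $\Ex[\sigma\one_R]<e^{-d}$.

Suppose not. Take $f$ from Theorem~\ref{th:reg} and put $A=f_{\le N}$, so that $\Ex[\sigma A]>0$. The cores of the singleton factors have total size at most $2D_0$. No element lies in all $k$ cores, since otherwise $\sigma\le0$ on the support of $A$.

We will reweight the singleton factors. Let $b_v(x_v)\in[0,1]$ satisfy $a_v=\Ex[f_{\{v\}}b_v]\ge\rho^2$. Then replacing each $f_{\{v\}}$ by $f_{\{v\}}b_v/a_v$ gives an $(\eps,1)$-spread system. To see this, include the $b_v$ in the cell in (\ref{eq:spread}) and divide by $\prod_{v\in S}a_v$. Only the coefficient of the error term $l=0$ changes, and it grows by at most $\rho^{-2k}\le e^{s_0}$.

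For nonempty $S\subsetneq[k]$, let $\nu_S$ be the distribution with density $f^S/\Ex f^S$. The bounds on $f$ and on the cores show that this density is at most $\exp(O(D_0\log n))$. Put $p_{S,i}=\nu_S(i\in\bigcap_{v\in S}x_v)$. By Fact~\ref{fact:kl},
$$\sum_i\big(\sqrt{p_{S,i}}-\rho^{|S|/2}\big)^2=O(D_0\log n)=o(\rho^{k-1}n).$$
Call $i$ \emph{good} if $p_{S,i}=(1\pm\eps)\rho^{|S|}$ for all these $S$. All but $o(n)$ elements are good, and a good element lies in no core.

Fix a good $i$, and reweight by $b_v=\one_{i\in x_v}$. The mean of $f^S$ becomes $p_{S,i}\,\Ex f^S/\prod_{v\in S}p_{\{v\},i}$, which is at least $1-O(\eps)$. The new system is therefore $(O(\eps),1)$-regular. By Theorem~\ref{th:count},
$$\Ex[Aw_i]\ge(1-O(\eps))\rho^k\ge\tfrac34\rho^k .$$

For $i'\ne i$, reweight instead by $b_v=\max(\one_{i,i'\in x_v},\rho^2)$. Lemma~\ref{lem:upper} gives $\Ex[Aw_iw_{i'}]\le2\prod_va_v$. By cleanness, $a_v\le5\rho^2$ if $i'$ is outside the $v$th core, and $a_v\le3\rho$ in any case. Every $i'$ misses some core, so
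$$\sum_{i'\ne i}\Ex[Aw_iw_{i'}]\le2n(5\rho^2)^k+O(D_0\rho^{k+1})\le\tfrac14\rho^k .$$

Now $w_i\one_{W=1}\ge w_i-\sum_{i'\ne i}w_iw_{i'}$. Summing over good $i$ gives $\Ex[A\one_{W=1}]\ge(1-o(1))\lambda/2$. As $\Ex A\le1+C\eps$, we get $\Ex[\sigma A]<0$, a contradiction.
\end{proof}

\subsection{The right exponent for three players}
For $k=3$, one extremal choice can replace the nested increments. We write $x,y,z$ for the three sets.

Let $D\ge1$ and $\theta=\eps/D$. A function $f$ with values in $[0,e^D]$, on a product of two finite probability spaces, is \emph{tame} if $\Ex[f\one_Q]\le(1+\eps)\Pr[Q]^{1-\theta}$ for every rectangle $Q$. The next lemma is a form of the triangle counting in \cite{KLM}.

\begin{lemma}\label{lem:tri}
If $f(y,z)$, $g(x,z)$, $h(x,y)$ are tame, then $\Ex[fgh]\le1+O(\eps)$. If they also have means at least $1-O(\eps)$, then $\Ex[fgh]\ge1-O(\eps)$.
\end{lemma}

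\begin{proof}
Let $p$ be an even integer between $1/(4\theta)$ and $1/(2\theta)$. For $u(z)\in[0,e^D]$, write $Tu=\Ex_z[fu]$. Integrating over the level sets of $u$ and using concavity, we get for every set $B$
$$\Ex[\one_BTu]\le a\Pr[B]^{1-\theta},\qquad a=(1+\eps)e^\eps(\Ex u)^{1-\theta}.$$
Hence $\Pr[Tu\ge t]\le(a/t)^{1/\theta}$, and $\|Tu\|_p\le2^{1/p}a$.

Apply this to $f$ with $u=g(x,\cdot)$, and then to $g$ with $u=1$. We obtain $\|\Ex_z[fg]\|_p\le1+O(\eps)$. Since $\|h\|_{p/(p-1)}\le1+O(\eps)$, the upper bound follows.

The same estimate holds for $M_f=\Ex_z[f(y,z)f(y',z)]$ and for the analogous $M_g$. Expanding the $p$th power and using (\ref{eq:psi}) as in Lemma~\ref{lem:psi},
$$\|\Ex_z\psi(f,g)\|_p^2\le\|(4+M_f)/5\|_p\,\|(4+M_g)/5\|_p\le1+O(\eps).$$
So $\Ex[h\,\psi(f,g)]\le1+O(\eps)$. Taking $h=1$ gives $\Ex[fg]\ge1-O(\eps)$, and likewise for $\Ex[fh]$ and $\Ex[gh]$. Taking the given $h$ then gives the lower bound.
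\end{proof}

\begin{theorem}\label{th:three}
For $k=3$ there is a constant $\kappa>0$ such that, for all large $n$, every cylinder intersection $R$ satisfies $\mu_1(R)\ge\kappa\,\mu_0(R)-\exp(-\kappa n^{1/3})$.
\end{theorem}

\begin{proof}
Fix a small $\eps$. Choose $0<\eta\le1/12$ with $\eta^{-6\eta}\le1+\eps$, and let $K=\eps^{-1/\eta}$. Take $\kappa$ small in terms of these constants. Put
$$d=\kappa n^{1/3},\qquad D=5d,\qquad\theta=\eps/D,\qquad s=2d/\theta .$$
Then $D+1\le\eps^4\rho^2n$ and $s\le\eps^4\rho n$. Let $\sigma=\kappa\one_{W=0}-\one_{W=1}$. We derive a contradiction from $\Ex[\sigma\one_R]\ge e^{-d}$. This proves the theorem with $\kappa/2$ in place of $\kappa$.

\emph{The extremal choice.} For a nonempty family $X$ of sets, let $\core(X)$ be its intersection, and put
$$\ell(X)=\log\frac{(2\rho)^{|\core(X)|}}{\pi(X)}\ge|\core(X)|\log2 .$$
Consider families $X,Y,Z$ and nonempty graphs $F\subseteq Y\times Z$, $G\subseteq X\times Z$, $H\subseteq X\times Y$. From now on, condition $\pi^3$ on $X\times Y\times Z$. Let $\alpha_F,\alpha_G,\alpha_H$ be the conditional probabilities of the graphs, and let $m=\Ex[\sigma\one_F\one_G\one_H]$. Choose the six objects to maximize
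$$m\,(\alpha_F\alpha_G\alpha_H)^{-\eta}\,e^{-\theta(\ell(X)+\ell(Y)+\ell(Z))/2}.$$
The maximum is at least $e^{-d}$, and $m\le(\alpha_F\alpha_G\alpha_H)^{1/3}$. Hence $\alpha_F\alpha_G\alpha_H\ge e^{-4d}$ and $\ell(X)+\ell(Y)+\ell(Z)\le s$. In particular, the cores have total size at most $2s$.

Let $f=\Ex_x[\sigma\one_F\one_G\one_H]/m$, and define $g,h$ similarly. Each has mean one. Everything we prove about one of them holds for all three.

Replacing $F$ by $F'\subseteq F$ shows that $\Ex[f\one_{F'}]\le(\alpha_{F'}/\alpha_F)^\eta$. Deleting a single edge and using $(1-t)^\eta\le1-\eta t$ gives
\begin{equation}\label{eq:low}
f\ge\eta\one_F/\alpha_F .
\end{equation}
Taking $F'=\{f>K/\alpha_F\}$ shows that $\hat f=f\one_{f\le K/\alpha_F}$ has mean at least $1-K^{-\eta}=1-\eps$.

\emph{Tameness.} Restrict all six objects to a sub-box of probability $v$ that carries a fraction $M$ of $m$. Cores can only grow, so maximality gives
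$$M/v\le v^{-\theta/2}\Big(\frac{\alpha'_F\alpha'_G\alpha'_H}{\alpha_F\alpha_G\alpha_H}\Big)^\eta ,$$
where primes denote the densities in the sub-box.

Suppose first that only one family is restricted. By (\ref{eq:low}), the two affected densities grow by factors of at most $M/(\eta v)$. It follows that $M/v\le v^{-\theta}/\eta$, so these factors are at most $v^{-\theta}\eta^{-2}$.

Now restrict $Y$ and $Z$. We get $M/v\le v^{-\theta/2}\big(\frac M{\eta v}\,v^{-\theta}\eta^{-4}\big)^\eta$, and hence $M\le\eta^{-6\eta}v^{1-\theta}$. Thus $\hat f$ and $\eta\one_F/\alpha_F$ are both tame.

\emph{The families.} We claim that a nonempty $I$ disjoint from $\core(X)$ satisfies
\begin{equation}\label{eq:clean}
v_1:=\Pr[I\subseteq x]\le4(2\rho)^{|I|}.
\end{equation}
Assume $v_1>0$. Split $X$ into $X_1=\{x\in X:I\subseteq x\}$ and its complement $X_0$, which has probability $v_0=1-v_1$. Let $X_a$ carry fractions $M_a,\gamma_a,\beta_a$ of $m,G,H$ respectively. Put $\tau=\theta/(2-4\eta)$. Maximality gives
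$$M_a\le\big(v_ae^{\tau(\ell(X_a)-\ell(X))}\big)^{1-2\eta}\gamma_a^\eta\beta_a^\eta .$$
Sum over $a$ and apply H\"older's inequality. This yields $1\le v_1((2\rho)^{|I|}/v_1)^\tau+v_0^{1-\tau}$. As $v_0^{1-\tau}\le1-(1-\tau)v_1$, we get $(2\rho)^{|I|}/v_1\ge(1-\tau)^{1/\tau}\ge1/4$, as claimed.

Next suppose that $i$ lies in two cores, say those of $X$ and $Y$. By (\ref{eq:low}), every edge $(y,z)\in F$ extends to a triple with $\sigma>0$, so $i\notin z$. Thus $w_i$ vanishes on the support of $A=\hat f\hat g\hat h$.

\emph{Typical elements.} Let $(x,y)$ have density $\hat h/\Ex\hat h\le e^{D+1}$. Then $I(x;y)\le D+1$. View $x$ and $y$ as bit strings, and put $T_i=(x_{<i},y_{>i})$. Let $a_i,b_i,c_i$ be the conditional probabilities, given $T_i$, of $i\in x$, $i\in y$, and $i\in x\cap y$.

The law of $\pi$ conditioned on $X$ is at most $e^s$ times the product law of $\pi$ conditioned on containing $\core(X)$. The chain rule, convexity, and Fact~\ref{fact:kl} therefore give
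\begin{align*}
\sum_i\Ex(\sqrt{c_i}-\sqrt{a_ib_i})^2&\le\sum_iI(x_i;y_i\mid T_i)\le I(x;y)\le\eps^4\rho^2n,\\
\sum_{i\notin\core(X)}\Ex(\sqrt{a_i}-\sqrt\rho)^2&\le D+1+s\le2\eps^4\rho n .
\end{align*}
The second bound also holds for $b_i$, by the chain rule in reverse order.

By Markov's inequality, $\sqrt{c_i}\ge(1-3\eps)\rho$ except with probability $O(\eps^2)$ over a uniform $i$ and $T_i$. So $\Ex c_i\ge(1-O(\eps))\rho^2$ for all but $O(\eps n)$ elements $i$. Under $\pi$ conditioned on $X$, Fact~\ref{fact:kl} likewise gives $\Pr[i\in x]=(1\pm O(\eps))\rho$ for all but $O(\eps n)$ elements.

Repeat this for the other two pairs. We find $n/2$ elements $i$, outside all cores, such that the sub-box $\{w_i=1\}$ has probability $(1\pm O(\eps))\rho^3$ and $\hat f,\hat g,\hat h$ have conditional means at least $1-O(\eps)$ on it.

\emph{Counting.} On a sub-box of probability $v$, the functions $v^\theta\hat f$, $v^\theta\hat g$, $v^\theta\hat h$ are tame. Note that $\theta\log n\to0$. For each of our $n/2$ elements, Lemma~\ref{lem:tri} gives $\Ex[Aw_i]\ge\rho^3/4$.

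By (\ref{eq:clean}), the sub-box $\{w_iw_{i'}=1\}$ has probability at most $2^{12}\rho^6$ if $i'\ne i$ lies in no core, and $O(\rho^5)$ if it lies in exactly one. Lemma~\ref{lem:tri} and $\rho^3n=2^{-18}$ give
$$\sum_{i'\ne i}\Ex[Aw_iw_{i'}]\le2^{14}n\rho^6+O(s\rho^5)\le\rho^3/8 .$$
Hence $\Ex[A\one_{W=1}]\ge\lambda/16$.

Put $B=\one_F\one_G\one_H/(\alpha_F\alpha_G\alpha_H)$. Then $A\le K^3B$, and $\Ex B\le2\eta^{-3}$ by Lemma~\ref{lem:tri}. For small $\kappa$,
$$\Ex[\sigma B]\le2\kappa\eta^{-3}-\lambda/(16K^3)<0 .$$
This contradicts $m>0$.
\end{proof}

\begin{remark}
The exponent $1/3$ is optimal for these distributions. The cylinder $\{x\cap y=\emptyset\}$ has $\mu_1$-measure zero and $\mu_0$-measure $\exp(-O(n^{1/3}))$.
\end{remark}

\subsection{Nondeterministic and small-bias protocols}\label{sec:nondet}
Put $L=n^{1/3}$ if $k=3$, and $L=n^{\alpha_k}$ if $k\ge4$.

\begin{corollary}
Fix $k\ge3$.
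\begin{enumerate}
\item Covering the inputs with $W=0$ by cylinder intersections that contain no input with $W=1$ requires $e^{\Omega(L)}$ of them. So unique disjointness has nondeterministic complexity $\Omega(L)$.
\item Suppose that a public-coin protocol of cost $c$ accepts with probability at least $\beta>0$ when $W=0$, and at most $\beta/2$ when $W=1$. Then $c+\log(1/\beta)=\Omega(L)$.
\item The total function $[W\ne1]$ has nondeterministic complexity $\Omega(L)$, and quantum nondeterministic complexity $O(\log n)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorems~\ref{th:main} and~\ref{th:three} give $\mu_1(R)\ge\kappa\mu_0(R)-\delta$, with $\kappa=\Omega(1)$ and $\delta=e^{-\Omega(L)}$. If $\mu_1(R)=0$ then $\mu_0(R)\le\delta/\kappa$. This proves the first claim, and also the lower bound in the third.

For the second claim, choose a constant $t$ with $2^{-t}\le\kappa/2$. Run the protocol $t$ times, and accept if every run accepts. For fixed coins, the accepted inputs form a disjoint union of at most $2^{tc}$ cylinder intersections. Summing over them and averaging gives $(\beta/2)^t\ge\kappa\beta^t-2^{tc}\delta$. Hence $(2^c/\beta)^t\ge\kappa/(2\delta)$.

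The quantum protocol follows \cite{Wol}. Prepare the uniform superposition of $|0\rangle,\ldots,|n\rangle$. For each $v$ in turn, a player who sees $x_v$ measures whether the register lies in $x_v\cup\{0\}$, and rejects if it does not. The last player then measures against the unit vector proportional to $-|0\rangle+\sum_{i\ge1}|i\rangle$. The acceptance probability is $(W-1)^2/(n+1)^2$, which is positive exactly when $W\ne1$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AFKLM} A.~Abboud, N.~Fischer, Z.~Kelley, S.~Lovett, R.~Meka. New graph decompositions and combinatorial Boolean matrix multiplication algorithms. STOC 2024.
\bibitem{ALWZ} R.~Alweiss, S.~Lovett, K.~Wu, J.~Zhang. Improved bounds for the sunflower lemma. Ann.\ of Math., 2021.
\bibitem{BFS} L.~Babai, P.~Frankl, J.~Simon. Complexity classes in communication complexity theory. FOCS 1986.
\bibitem{BPSW} P.~Beame, T.~Pitassi, N.~Segerlind, A.~Wigderson. A strong direct product theorem for corruption and the multiparty communication complexity of disjointness. Comput.\ Complexity, 2006.
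\bibitem{CFL} A.~Chandra, M.~Furst, R.~Lipton. Multi-party protocols. STOC 1983.
\bibitem{CA} A.~Chattopadhyay, A.~Ada. Multiparty communication complexity of disjointness. arXiv:0801.3624.
\bibitem{FHHK} Y.~Filmus, H.~Hatami, K.~Hosseini, E.~Kelman. Sparse graph counting and Kelley--Meka bounds for binary systems. FOCS 2024.
\bibitem{FMPTW} S.~Fiorini, S.~Massar, S.~Pokutta, H.~R.~Tiwary, R.~de~Wolf. Exponential lower bounds for polytopes in combinatorial optimization. J.~ACM, 2015.
\bibitem{GPW} M.~G\"o\"os, T.~Pitassi, T.~Watson. Query-to-communication lifting for BPP. FOCS 2017.
\bibitem{Gow} W.~T.~Gowers. Hypergraph regularity and the multidimensional Szemer\'edi theorem. Ann.\ of Math., 2007.
\bibitem{JLLOS} M.~Jaber, Y.~P.~Liu, S.~Lovett, A.~Ostuni, M.~Sawhney. Quasipolynomial bounds for the corners theorem. FOCS 2025.
\bibitem{KLM} Z.~Kelley, S.~Lovett, R.~Meka. Explicit separations between randomized and deterministic number-on-forehead communication. STOC 2024.
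\bibitem{KL} Z.~Kelley, X.~Lyu. More efficient sifting for grid norms, and applications to multiparty communication complexity. arXiv:2505.01587.
\bibitem{KM} Z.~Kelley, R.~Meka. Strong bounds for 3-progressions. FOCS 2023.
\bibitem{LS} T.~Lee, A.~Shraibman. Disjointness is hard in the multiparty number-on-the-forehead model. Comput.\ Complexity, 2009.
\bibitem{NRS} B.~Nagle, V.~R\"odl, M.~Schacht. The counting lemma for regular $k$-uniform hypergraphs. Random Structures Algorithms, 2006.
\bibitem{RY} A.~Rao, A.~Yehudayoff. Simplified lower bounds on the multiparty communication complexity of disjointness. CCC 2015.
\bibitem{Raz} A.~Razborov. On the distributional complexity of disjointness. Theoret.\ Comput.\ Sci., 1992.
\bibitem{She} A.~Sherstov. Communication lower bounds using directional derivatives. J.~ACM, 2014.
\bibitem{WWY} H.~Wang, P.~Wu, G.~Yang. Exponential quantum advantage in number-on-forehead communication. arXiv:2609.40273.
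\bibitem{Wol} R.~de~Wolf. Nondeterministic quantum query and communication complexities. SIAM J.\ Comput., 2003.
\end{thebibliography}
\end{document}
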